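\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakk}{\mathfrak{k}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\rmH}{\mathrm{H}}
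\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Xt}{\widetilde{X}}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Irrationality of the Coble quartic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $C$ be any smooth projective complex curve of genus three.
We prove that the moduli space of semistable rank two vector bundles with trivial determinant on $C$ is not rational, and not even ruled.
For non-hyperelliptic $C$, this moduli space is the Coble quartic in $\PP^7$.
In rank two and genus three, a moduli space with fixed determinant is therefore rational exactly when it carries a Poincar\'{e} family.
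The proof rests on a birational invariant of smooth projective sixfolds with values in $\Z/2$, which we construct from quantum cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g \geq 2$, and let $\xi$ be a line bundle of degree $d$ on $C$.
Write $\frakM_{n, \xi}$ for the moduli space of semistable vector bundles of rank $n \geq 2$ with determinant $\xi$.
By a theorem of Ramanan, some non-empty open part of $\frakM_{n, \xi}$ carries a Poincar\'{e} family if and only if $n$ and $d$ are coprime \cite{Ra}.
Biswas and Hoffmann have found the corresponding criterion for all reductive structure groups \cite{BH}.
When a Poincar\'{e} family exists, $\frakM_{n, \xi}$ is rational.
This was proved by Newstead in many cases, including $n = 2$ \cite{Ne}, and by King and Schofield in general \cite{KS}.

Now suppose that $n$ and $d$ are not coprime. The simplest instance is the unirational variety $\frakM_{2, \calO}$.
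It is $\PP^3$ for $g = 2$ \cite{NR1}. For a non-hyperelliptic curve of genus three, it is the quartic in $\PP^7$ discovered by Coble \cite{NR2}.
Its rationality for $g \geq 3$ is an old problem, raised for the Coble quartic for example in \cite{Pa}.
The expectation that $\frakM_{2, \calO}$ is always rational goes back to the work of Tyurin and Newstead.
Sink and Tevelev have recently supported it with evidence from derived categories \cite{ST}.

In this paper, we show that this expectation fails in genus three.
For \emph{every} curve of genus three, $\frakM_{2, \calO}$ is not rational, and it is not even birational to a product $Y \times \PP^1$ (Theorem \ref{thm:main}).
Rationality is thus equivalent to the existence of a Poincar\'{e} family in this rank and genus (Corollary \ref{cor:poincare}),
and the moduli spaces of even and of odd degree are not birational (Corollary \ref{cor:degree}).
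Our method is specific to dimension six. It does not decide stable rationality, nor the case $g \geq 4$.

The proof follows the strategy of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}.
They split the quantum connection of a variety $X$ into pieces, called atoms, and follow these through a weak factorization
by means of Iritani's blow-up formula \cite{Ir1, Ir2}.
See \cite{Gu, BFGMP} for further applications to fourfolds, \cite{CCKKM} for the use of the exponents of the connection,
and \cite{CKPZ} for conic bundles over surfaces.
In such applications, one typically finds an atom of $X$ that cannot come from a center of codimension at least two.
Here the relevant atom is that of the Kummer threefold of $C$, and threefolds can of course be blown up in a sixfold.
Our obstruction is instead the \emph{parity} of a multiplicity.
We define a number $\nu( X)$ that counts certain atoms of three-dimensional type.
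Blowing up a threefold $Z$ in a sixfold adds $2 \nu( Z)$, and we prove that $\nu( Z)$ is even for every smooth projective fourfold $Z$ (Theorem \ref{thm:fourfold}).
So $\nu$ modulo $2$ is a birational invariant of sixfolds (Theorem \ref{thm:parity}).

To apply this invariant, we need a smooth model $S$ of $\frakM_{2, \calO}$. It is described in Section \ref{sec:moduli}, where the main results are also stated.
Sections \ref{sec:essential} and \ref{sec:fourfolds} construct the invariant, and do not involve vector bundles.
In Section \ref{sec:curves}, we compute part of the quantum cohomology of $S$, using Pauly's theorem that the Coble quartic is self-dual \cite{Pa}.
From this we deduce $\nu( S) = 1$ in Section \ref{sec:proof}.

\section{The moduli space and its desingularization} \label{sec:moduli}

All varieties are irreducible and defined over $\C$. Cohomology has complex coefficients unless stated otherwise.
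A variety is \emph{ruled} if it is birational to $Y \times \PP^1$ for some variety $Y$.

Let $C$ be a smooth projective curve of genus three, and put $\frakM := \frakM_{2, \calO}$. This is a normal projective variety of dimension six.
\begin{theorem} \label{thm:main}
  The moduli space $\frakM$ is not ruled. In particular, it is not rational.
\end{theorem}
This theorem is proved in Section \ref{sec:proof}. We first note two consequences.
\begin{corollary} \label{cor:poincare}
  The following conditions on a line bundle $\xi$ on $C$ are equivalent:
  \begin{itemize}
   \item[i)] $\frakM_{2, \xi}$ is rational.
   \item[ii)] $\frakM_{2, \xi}$ is ruled.
   \item[iii)] Some non-empty open subscheme of $\frakM_{2, \xi}$ carries a Poincar\'{e} family.
   \item[iv)] The degree of $\xi$ is odd.
  \end{itemize}
\end{corollary}
\begin{proof}
  Conditions (iii) and (iv) are equivalent by \cite{Ra}. They imply (i) by \cite{Ne, KS}, and hence (ii).
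  If $\deg( \xi)$ is even, then $\frakM_{2, \xi} \cong \frakM$ is not ruled.
\end{proof}
\begin{corollary} \label{cor:degree}
  The moduli spaces of all semistable rank two bundles on $C$ of degree $0$ and of degree $1$ are not birational.
\end{corollary}
\begin{proof}
  The determinant maps of both spaces have unirational fibers, and their targets contain no rational curves.
  So a birational map would restrict to a birational map between general fibers. This contradicts Corollary \ref{cor:poincare}.
\end{proof}

Let $J$ be the Jacobian of $C$, with principal polarization $\theta$.
The singular locus of $\frakM$ is the Kummer variety $\Kum = J/\pm 1$ of bundles $L \oplus L^{-1}$.
Put $J^{\circ} := J \setminus J[2]$ and $\Kum^{\circ} := J^{\circ}/\pm 1$.
Luna's slice theorem gives the following \'{e}tale local models of $\frakM$; see \cite{La} or \cite{KL}.
\begin{itemize}
 \item[(a)] At $L \oplus L^{-1} \in \Kum^{\circ}$, the model is the product of $\mathbb{A}^3$ with the cone of tensors of rank at most one
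  in $\rmH^1( C, L^2) \otimes \rmH^1( C, L^{-2}) \cong \C^2 \otimes \C^2$.
 \item[(b)] At the remaining $64$ points of $\Kum$, the model is the hypersurface $t^2 = \det G$, where $G$ is a symmetric $3 \times 3$ matrix.
\end{itemize}
The Jacobian ideal of $\frakM$ is the sixth Fitting ideal of $\Omega^1_{\frakM}$.
In a hypersurface model, it is generated by the partial derivatives of the equation. Let
\begin{equation*}
  \pi: S \longrightarrow \frakM
\end{equation*}
be its blow-up, with exceptional Cartier divisor $D \subseteq S$.

According to \cite{DN}, the variety $\frakM$ is locally factorial, $\Pic( \frakM)$ is generated by an ample class $\Theta$, and the canonical class is $-4 \Theta$.
We denote all pullbacks of $\Theta$ again by $\Theta$. Thus $\Theta = 2 \theta$ on $J$. On $S$, we put
\begin{equation*}
  \Theta' := 3 \Theta - D.
\end{equation*}

Let $\calP$ be a Poincar\'{e} line bundle on $C \times J$, trivialized over a point of $C$.
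The sheaves $V_{\pm} := \mathrm{R}^1 \pr_{2*} ( \calP^{\pm 2})$ are vector bundles of rank two over $J^{\circ}$. Grothendieck-Riemann-Roch gives
\begin{equation} \label{eq:c1V}
  c_1( V_{\pm}) = 4 \theta = 2 \Theta.
\end{equation}
Let $P_{\pm} \to J^{\circ}$ be the bundle of lines in $V_{\pm}$, and let $h_{\pm}$ be the class of $\calO( 1)$ on it.
\begin{lemma} \label{lemma:S}
  The blow-up $S$ has the following properties.
  \begin{itemize}
   \item[i)] $S$ is smooth, and $D$ is integral. The Hodge-Deligne polynomial of each fiber of $\pi$ over $\Kum \setminus \Kum^{\circ}$ is a polynomial in $uv$.
   \item[ii)] Over $\Kum^{\circ}$, the divisor $D$ is the quotient of $P_+ \times_{J^{\circ}} P_-$ by an involution that covers $-1$ and exchanges the factors.
    The class $h := -D|_D$ pulls back to $h_+ + h_-$.
   \item[iii)] The classes $\Theta$ and $\Theta'$ form a basis of $\rmH^2( S, \Q)$, and $c_1( S) = \Theta + \Theta'$.
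   \item[iv)] If $C$ varies in a smooth family over a smooth base, then $S$ varies in a smooth projective family.
  \end{itemize}
\end{lemma}
\begin{proof}
  In model (a), we blow up the vertex of the cone. The result is smooth, the exceptional fiber is $\PP^1 \times \PP^1$, and the discrepancy is $1$.
  In the moduli stack, the locus of bundles $L \oplus L^{-1}$ has normal bundle $V_+ \oplus V_-$, on whose summands the automorphism group $\Gm$ acts with opposite weights.
  Taking invariants, we see that the normal cone of $\Kum^{\circ}$ in $\frakM$ pulls back to the cone of tensors of rank at most one in $V_+ \otimes V_-$.
  This proves (ii).

  In model (b), the Jacobian ideal is generated by $t$ and the entries of the adjugate matrix $\adj G$.
  On the chart where $t$ generates it, put $B := \adj( G)/t$. Then $G = \adj B$ and $t = \det B$.
  So this chart is the affine space of all symmetric matrices $B$, and $D$ is given by $\det B = 0$.

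  Up to the action of $\GL_3$, there is only one other chart to consider. On it, the ideal is generated by $m := \det G'$,
  where $G'$ is the upper left $2 \times 2$ block of $G$.
  Write the last column of $\adj G$ as $m \cdot (a, b, 1)^{\top}$, and write $t = m c$.
  Let $g$ be the identity matrix with its last column replaced by $(a, b, 1)^{\top}$. From $G \cdot \adj G = t^2$, we get
  \begin{equation*}
    g^{\top} G g = G' \oplus (m c^2) \qquad\text{and}\qquad \adj G = m \cdot g \big( c^2 \adj( G') \oplus (1) \big) g^{\top}.
  \end{equation*}
  So this chart is the affine space with coordinates $G', a, b, c$, and $D$ is given by $\det G' = 0$.

  Thus $S$ is smooth and $D$ is reduced. The fiber over the origin is the disjoint union of the cone of all $B$ of rank at most one and a copy of $\PP^2$.
  It has dimension three, so $D$ is irreducible. This proves (i).

  We have $h^{2, 0}( S) = 0$ because $S$ is unirational. Hence $\Theta$ and $D$ form a basis of $\rmH^2( S, \Q)$.
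  The canonical class of $S$ is $-4 \Theta + D$, and (iii) follows.

  Finally, the slice theorem applies to the relative moduli space as well.
  It shows that this space is \'{e}tale locally the product of the base with one of the above models, or with $\mathbb{A}^6$.
  Blowing up the relative Jacobian ideal proves (iv).
\end{proof}
\begin{lemma} \label{lemma:duality}
  Suppose that $C$ is not hyperelliptic. Then some automorphism of $S$ exchanges $\Theta$ and $\Theta'$. In particular, both classes are nef.
\end{lemma}
\begin{proof}
  The linear system $|\Theta|$ embeds $\frakM$ as a quartic in $\PP^7$ \cite{NR2}.
  Its eight partial derivatives generate the Jacobian ideal.
  So $S$ is the closure of the graph of the Gauss map in $\PP^7 \times (\PP^7)^{\vee}$, and $\Theta$ and $\Theta'$ are the two hyperplane classes.

  By biduality, $S$ is also the blow-up of the dual hypersurface $\frakM^{\vee}$ in its Jacobian ideal.
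  But $\frakM^{\vee} \cong \frakM$ as polarized varieties, due to \cite[Theorem 3.1]{Pa}.
  This yields an automorphism of $S$ which takes $\Theta$ to $\Theta'$. It preserves $c_1( S) = \Theta + \Theta'$, so it takes $\Theta'$ to $\Theta$.
\end{proof}

\section{Essential eigenvalues} \label{sec:essential}

In this section, $X$ is an arbitrary smooth projective variety. We put
\begin{equation*}
  \rmH^{[k]} = \rmH^{[k]}( X) := \bigoplus_p \rmH^{p+k, p}( X),
\end{equation*}
and denote the Poincar\'{e} pairing by $(\_, \_)$. Curve classes $d$ are taken modulo torsion.

Choose a real homogeneous basis $\phi_0 = 1, \phi_1, \ldots$ of $\rmH^{[0]}$, and let $\tau = \sum t_i \phi_i$ be the general point of this space.
The quantum product at $\tau$ is defined in terms of genus zero Gromov-Witten invariants by
\begin{equation*}
  (a \star b, c) := \sum_d \sum_{n \geq 0} \frac{Q^d}{n!} \langle a, b, c, \tau, \ldots, \tau \rangle_{0, n+3, d}.
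\end{equation*}
Give $Q^d$ the degree $c_1( X) \cdot d$, and give $t_i$ the degree $1 - \deg( \phi_i)/2$.
By the string, divisor and dimension axioms, the structure constants of $\star$ are homogeneous series
\begin{equation} \label{eq:series}
  \sum_d Q^d e^{\tau \cdot d} f_d,
\end{equation}
where each $f_d$ is a polynomial in the $t_i$ with $\deg( \phi_i) \neq 2$.
Let $R_X$ be the graded integral domain spanned by all homogeneous series of this form, with $d$ effective.
Let $K$ be an algebraically closed field containing $R_X$.

Since virtual classes are algebraic, $\rmH^{[k]} \star \rmH^{[l]} \subseteq \rmH^{[k+l]} \otimes K$. Hence
\begin{equation*}
  A := \rmH^{[0]} \otimes K
\end{equation*}
is a commutative Frobenius algebra, and
\begin{equation*}
  M := \rmH^{[2]} \otimes K \qquad\text{and}\qquad \overline{M} := \rmH^{[-2]} \otimes K
\end{equation*}
are mutually dual $A$-modules. Let $U$ be quantum multiplication by the Euler element $E := c_1( X) + \sum \deg( t_i) t_i \phi_i$.
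Let $\mu$ act on $\rmH^k( X)$ as the scalar $(k - \dim X)/2$. The quantum connection consists of the commuting operators
\begin{equation*}
  \nabla := z \partial_z - z^{-1} U + \mu \qquad\text{and}\qquad \nabla_{\gamma} := \partial_{\gamma} + z^{-1} \gamma \star \quad\text{for } \gamma \in \rmH^{[0]}.
\end{equation*}
Given $\lambda \in K$ and an $A$-module $N$, we write $N_{\lambda} \subseteq N$ for the generalized $\lambda$-eigenspace of $U$.
The following two facts are standard.
\begin{lemma} \label{lemma:local}
  Let $\lambda$ be an eigenvalue of $U$ on $A$.
  \begin{itemize}
   \item[i)] The algebra $A_{\lambda}$ is local, and its character sends $\gamma \in \rmH^{[0]}$ to $\partial_{\gamma} \lambda$.
   \item[ii)] Quantum multiplication by a class in $\rmH^{2, 0}( X)$ or $\rmH^{0, 2}( X)$ is the cup product.
  \end{itemize}
\end{lemma}
\begin{proof}
  We may assume that $K$ is algebraic over $R_X$, so the derivations $\partial_{\gamma}$ extend to $K$.
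  The relation $[\nabla_{\gamma}, \nabla] = 0$ gives $\partial_{\gamma} U = \gamma \star + [\gamma \star, \mu]$.
  Let $\varepsilon$ be the projection of $A$ onto a local factor, with character $\chi$.
  Since $\partial_{\gamma} \varepsilon$ exchanges the image and the kernel of $\varepsilon$, we obtain
  \begin{equation*}
    \partial_{\gamma} \tr( \varepsilon U) = \tr( \varepsilon \, \partial_{\gamma} U) = \tr( \varepsilon \, \gamma \star).
  \end{equation*}
  This means $\partial_{\gamma} \chi( E) = \chi( \gamma)$. So $\chi( E)$ determines $\chi$, which proves (i).
  Part (ii) follows from the divisor axiom, because such classes vanish on curves.
\end{proof}

Let $N$ be a finite-dimensional vector space over $K$ with endomorphisms $U$ and $\mu$. Then $\nabla$ makes $N(\!(z)\!)$ a differential module.
We denote by $m_{\lambda}( N)$ the multiplicity of
\begin{equation*}
  \big( K(\!(z)\!), \; z \partial_z - \lambda/z + 1/2 \big)
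\end{equation*}
among its composition factors. This number is additive in exact sequences, and does not change if we add an integer to $\mu$.
By the classification of formal differential modules \cite[Chapter 3]{PS}, it counts the exponents in $\frac{1}{2} + \Z$
of the regular singular direct summand of $\nabla + \lambda/z$. In particular, it does not change if we enlarge $K$.
\begin{lemma} \label{lemma:splitting}
  Let $N$ be as above.
  \begin{itemize}
   \item[i)] Let $N = \bigoplus N_i$ be a $U$-stable decomposition whose summands have pairwise no eigenvalue in common.
    Then a change of basis $\id + O( z)$ turns $\nabla$ into a direct sum of operators
    \begin{equation*}
      z \partial_z - z^{-1} U|_{N_i} + \mu_i + O( z)
    \end{equation*}
    on the $N_i(\!(z)\!)$, where the $\mu_i$ are the diagonal blocks of $\mu$. There are no nonzero homomorphisms between different summands.
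   \item[ii)] If $\lambda$ is not an eigenvalue of $U$, then $m_{\lambda}( N) = 0$.
   \item[iii)] If $\mu$ is multiplication by an integer, then $m_{\lambda}( N) = 0$ for all $\lambda$.
  \end{itemize}
\end{lemma}
\begin{proof}
  Part (i) is the classical splitting lemma. The commutator with $U$ is invertible on off-diagonal blocks, so these blocks can be removed order by order in $z$.
  For the same reason, the leading coefficient of a homomorphism between different summands vanishes.

  If $U - \lambda$ is invertible, then $\nabla + \lambda/z$ has no regular singular part. This proves (ii).

  For (iii), we may assume that $n := U - \lambda$ is nilpotent. Then conjugation by $\exp( n/z)$ turns $\nabla + \lambda/z$ into $z \partial_z + \mu$,
  whose exponents are integers.
\end{proof}
The proof of (i) also works over a local ring, provided that the eigenvalues of different summands remain distinct modulo the maximal ideal.
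If $\nabla$ commutes with further operators $\nabla_{\gamma}$, then their off-diagonal blocks are homomorphisms, and hence zero.
\begin{definition} \label{def:nu}
  Let $\fraka_{\lambda}$ denote the image of $A$ in $\End( M_{\lambda})$. An eigenvalue $\lambda$ of $U$ on $M$ is \emph{essential} if
  \begin{itemize}
   \item[i)] $m_{\lambda}( M) > 0$, and
   \item[ii)] the local algebra $\fraka_{\lambda}$ is not Gorenstein.
  \end{itemize}
  We denote the number of essential eigenvalues by $\nu( X)$.
\end{definition}
The number $\nu( X)$ can be computed over any algebraically closed field that contains the ring generated by the structure constants and the coefficients of $E$.

The annihilator of $M$ in $A$ is the orthogonal complement of the ideal
\begin{equation*}
  I := M \star \overline{M} \subseteq A.
\end{equation*}
So $I_{\lambda}$ is the dual module of $\fraka_{\lambda}$, and condition (ii) says that $I_{\lambda}$ is not principal.
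\begin{example} \label{ex:nu}
  If $\dim X \leq 2$, then $\mu = 0$ on $M$. Hence $\nu( X) = 0$ by Lemma \ref{lemma:splitting}.iii.

  If $X$ is an abelian threefold, then $\star$ is the cup product, $U$ acts on $M$ as the scalar $t_0$, and $\mu$ has eigenvalues $\pm 1/2$ on $M$.
  The algebra $\fraka_{t_0}$ has the nine-dimensional socle $\rmH^{1, 1} \otimes K$. Hence $\nu( X) = 1$.
\end{example}
\begin{proposition} \label{prop:blowup}
  Let $\Xt$ be the blow-up of $X$ in a smooth subvariety $Z$ of codimension $r \geq 2$. Then $\nu( \Xt) = \nu( X) + (r-1) \nu( Z)$.
\end{proposition}
In order to prove this, we recall Iritani's theorem \cite[Theorems 1.1 and 5.18]{Ir1}; see also \cite[Sections 1 and 2]{Ir2}.
Let $\tilde{\tau}$ be the general point of $\rmH^*( \Xt)$, and let $\Lambda$ be the graded power series ring $\C[\frakq^{\pm 1/(2r-2)}][\![Q, \tilde{\tau}]\!]$,
where $Q$ is the Novikov variable of $X$, and $\frakq$ has degree $r-1$.
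The Novikov monomial of a curve class on $\Xt$ or $Z$ with image $d$ in $X$ is sent to $Q^d$ times the power of $\frakq$ that makes the degrees agree.
The theorem provides the following data.
\begin{itemize}
 \item[(a)] There are homogeneous formal maps $\tau( \tilde{\tau})$ to $\rmH^*( X)$ and $\varsigma_j( \tilde{\tau})$ to $\rmH^*( Z)$, for $0 \leq j \leq r-2$,
  with coefficients in $\Lambda$. The Jacobian matrix of $(\tau, \varsigma_0, \ldots, \varsigma_{r-2})$ is invertible over $\Lambda$.
 \item[(b)] There is an isomorphism $\Psi$ from $\rmH^*( \Xt)$ to $\rmH^*( X) \oplus \rmH^*( Z)^{\oplus (r-1)}$ over $\Lambda[\![z]\!]$.
  It identifies the quantum connection of $\Xt$ with the direct sum of those of $X$ and $Z$, pulled back along $\tau$ and the $\varsigma_j$.
\end{itemize}
Moreover, $\tau$, $\varsigma_j$ and $\Psi$ are equivariant for the Hodge group \cite[Proposition 8]{Ir2}.
In particular, they are equivariant for the action of $\Gm$ which has weight $k$ on $\rmH^{[k]}$.
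\begin{proof}[Proof of Proposition \ref{prop:blowup}]
  We restrict $\tilde{\tau}$ to $\rmH^{[0]}( \Xt)$. Then $\Lambda$ becomes an integral domain; let $K$ be an algebraically closed field containing it.
  By equivariance, $\tau$ and the $\varsigma_j$ take values in $\rmH^{[0]}$, their Jacobian matrix is still invertible, and $\Psi$ respects the spaces $\rmH^{[k]}$.

  We claim that the resulting graded homomorphisms from $R_{\Xt}$, $R_X$ and $R_Z$ to $\Lambda$ are injective.
  Consider for example a nonzero series \eqref{eq:series} in $R_Z$, and substitute $\varsigma_j$ into it.
  Among the images in $X$ of the classes $d$ with $f_d \neq 0$, let $d'$ have minimal degree with respect to an ample class.
  The coefficient of $Q^{d'}$ is then a finite sum
  \begin{equation*}
    \sum_{d \mapsto d'} \frakq^{k( d)} e^{\varsigma \cdot d} f_d( \varsigma), \qquad \varsigma := \varsigma_j|_{Q = 0}.
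  \end{equation*}
  Up to their constant terms, the components of $\varsigma$ are part of a system of formal coordinates.
  Different classes $d$ define different linear forms on $\rmH^{1, 1}( Z)$, so their exponentials are linearly independent over polynomials.
  Hence the sum is nonzero. The same argument applies to $X$ and $\Xt$.

  We may therefore compute all the numbers $\nu$ over $K$. The terms of order $z^{-1}$ in (b) show that $\Psi|_{z = 0}$ induces an isomorphism of algebras
  \begin{equation*}
    A( \Xt) \cong A( X) \times A( Z)^{r-1}
  \end{equation*}
  which respects the Euler elements, and a compatible isomorphism of modules $M( \Xt) \cong M( X) \oplus M( Z)^{\oplus (r-1)}$.
  Due to Lemma \ref{lemma:local}.i, each eigenvalue $\lambda$ of $\Xt$ belongs to exactly one of these $r$ factors.
  This factor has the same algebra $\fraka_{\lambda}$ as $\Xt$. It also has the same multiplicity $m_{\lambda}$, by (b) and Lemma \ref{lemma:splitting}.ii.
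\end{proof}
\begin{corollary} \label{cor:product}
  If $Y$ is smooth and projective, then $\nu( Y \times \PP^1) = 2 \nu( Y)$.
\end{corollary}
\begin{proof}
  Choose a point on a line in $\PP^3$. We can blow up the point and then the strict transform of the line,
  or blow up the line and then the fiber over the point. Both procedures give the same toric threefold. Taking the product with $Y$, we get
  \begin{equation*}
    2 \nu( Y) + \nu( Y \times \PP^1) = \nu( Y \times \PP^1) + \nu( Y \times \PP^1). \qedhere
  \end{equation*}
\end{proof}

\section{Fourfolds and sixfolds} \label{sec:fourfolds}

\begin{theorem} \label{thm:fourfold}
  If $Z$ is a smooth projective fourfold, then $\nu( Z)$ is $0$ or $2$.
\end{theorem}
\begin{theorem} \label{thm:parity}
  The parity of $\nu( X)$ is a birational invariant of smooth projective sixfolds $X$. If $X$ is ruled, then $\nu( X)$ is even.
\end{theorem}
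\begin{proof}[Proof of Theorem \ref{thm:parity}]
  Birational smooth projective varieties are connected by a chain of blow-ups and blow-downs of smooth projective varieties
  in smooth centers $Z$ \cite[Theorem 0.1.1]{AKMW}. By Proposition \ref{prop:blowup}, each step changes $\nu$ by $\pm (5 - \dim Z) \nu( Z)$.
  This number is zero for $\dim Z \leq 2$ by Example \ref{ex:nu}. It is clearly even for $\dim Z = 3$, and it is even for $\dim Z = 4$ by Theorem \ref{thm:fourfold}.
  The second claim now follows from Corollary \ref{cor:product}.
\end{proof}

The rest of this section contains the proof of Theorem \ref{thm:fourfold}. We begin with a remark about real structures.
Let complex conjugation fix the $Q^d$ and the $t_i$. Then $(a, \bar{b})$ is a hermitian form on $\rmH^{[2]} \otimes R_X$,
and the operators $\phi_i \star$ are self-adjoint for it, because Gromov-Witten invariants are real.
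A definite hermitian form over $\C$ stays anisotropic over $R_X$, as one sees by looking at leading terms.
\begin{lemma} \label{lemma:reduced}
  Consider an anisotropic hermitian form over a field of characteristic zero with involution.
  Commuting self-adjoint operators generate a geometrically reduced algebra.
\end{lemma}
\begin{proof}
  This algebra is commutative and stable under taking adjoints. If $a$ is nilpotent, then $a^* a$ is nilpotent and self-adjoint.
  By anisotropy, $a^* a = 0$, and hence $a = 0$. In characteristic zero, reduced algebras are geometrically reduced.
\end{proof}

Now let $Z$ be a smooth projective fourfold. We use the notation of Section \ref{sec:essential} for $Z$. Put
\begin{equation*}
  \Sigma := \rmH^{2, 0}( Z) \cdot \rmH^{0, 2}( Z) \subseteq \rmH^{2, 2}( Z), \qquad M' := \rmH^{2, 0}( Z) \star A \subseteq M, \qquad I' := \Sigma \star A \subseteq I.
\end{equation*}
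Let $\Pi \subseteq M$ consist of the elements annihilated by $\rmH^{0, 2}( Z)$.
Due to Lemma \ref{lemma:local}.ii, all these products are cup products. Thus $M'$, $I'$ and $\Pi$ are $A$-submodules which are graded by cohomological degree.
In particular, both $U$ and $\mu$ act on them.
\begin{lemma} \label{lemma:Pi}
  Let $\lambda \in K$ be given.
  \begin{itemize}
   \item[i)] The ideal $I_{\lambda}$ is principal if and only if $I'_{\lambda}$ is principal.
   \item[ii)] If $m_{\lambda}( I') = 0$, then $m_{\lambda}( M) = 0$.
  \end{itemize}
\end{lemma}
\begin{proof}
  The module $\Pi$ has no component of type $(2, 0)$, since $\sigma \bar{\sigma} \neq 0$ for every nonzero holomorphic $2$-form $\sigma$.
  It has no component of type $(4, 2)$ by Poincar\'{e} duality.
  So it lies in $\rmH^{3, 1}$. As $\Pi$ is stable under the cup product with an ample class, it consists of primitive classes.

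  By the Hodge-Riemann relations, our hermitian form is therefore definite on $\Pi \cap \rmH^{[2]}$.
  Since $\Pi$ is the orthogonal complement of $M'$, we get $M = M' \oplus \Pi$. The definition of $\Pi$ gives $M' \star \overline{\Pi} = 0$. Hence
  \begin{equation*}
    I = I' + \Pi \star \overline{\Pi}.
  \end{equation*}
  The nilradical of $A$ annihilates $\Pi$ by Lemma \ref{lemma:reduced}. So $(\Pi \star \overline{\Pi})_{\lambda}$ lies in the socle of the local Frobenius algebra $A_{\lambda}$.
  This socle has dimension one, and is contained in every nonzero ideal.
  Thus either $I_{\lambda} = I'_{\lambda}$, or $I'_{\lambda} = 0$ and $\dim I_{\lambda} = 1$. This proves (i).

  Multiplication by the elements of a basis of $\rmH^{0, 2}( Z)$ embeds $M/\Pi$ into a direct sum of copies of $I'$.
  This embedding commutes with $U$, and shifts $\mu$ by $1$. Moreover, $m_{\lambda}( \Pi) = 0$ by Lemma \ref{lemma:splitting}.iii. This proves (ii).
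\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourfold}]
  If $\dim \Sigma \leq 1$, then $I'$ is principal, and $\nu( Z) = 0$ by Lemma \ref{lemma:Pi}.i. So we assume $\dim \Sigma \geq 2$.

  Consider the maximal rationally connected fibration of $Z$; see \cite[Section IV.5]{Ko}.
  All holomorphic forms on $Z$ come from a smooth projective model of its base, and $\dim \Sigma$ does not change under blow-ups.
  If this base had dimension at most two, then $\Sigma$ would have dimension at most one.
  Hence a very general fiber $F \subseteq Z$ is a point, or a smooth rational curve with trivial normal bundle.
  Every genus zero stable map that meets $F$ has its image in $F$.

  Let $\frakp \subseteq A$ be spanned by the class $\pt$ of a point and the class $f$ of $F$. We claim that $\frakp$ is an ideal.
  This is clear if $F$ is a point, since then all invariants of nonzero degree with an insertion $\pt$ vanish.

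  Suppose $F \cong \PP^1$. An invariant of nonzero degree with an insertion $\pt$ or $f$ is computed on stable maps into $F$.
  So it vanishes if another insertion has degree at least four. The string and divisor axioms reduce the remaining invariants to
  $\langle \pt \rangle_{0, 1, kf}$ and $\langle f \rangle_{0, 1, kf}$ with $k \geq 1$. Here the virtual dimension is $2k + 2$.
  The only nonzero one is therefore $\langle \pt \rangle_{0, 1, f} = 1$. With $\eta := Q^f e^{\tau \cdot f}$, we obtain
  \begin{equation} \label{eq:fiber}
    \gamma \star f = \gamma \cup f \qquad\text{and}\qquad \gamma \star \pt = \gamma \cup \pt + (\gamma \cdot f) \eta f
  \end{equation}
  for all $\gamma \in \rmH^{[0]}$. This proves the claim.

  It follows that $\frakk := \frakp^{\perp}$ is a graded ideal in $A$. It is the kernel of the restriction to $F$. We filter $I'$ by the graded submodules
  \begin{equation} \label{eq:filtration}
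    I' \; \supseteq \; \frakk I' = \Sigma \cup \frakk \; \supseteq \; \frakk I' \cap \frakp \; \supseteq \; 0.
  \end{equation}
  The first quotient is a quotient of $\Sigma \otimes A/\frakk$, and the last is a submodule of $\frakp$.
  Since $\frakk I'$ lies in degrees $6$ and $8$, the middle quotient is concentrated in degree $6$.
  By Lemma \ref{lemma:splitting}.iii, it does not contribute to any $m_{\lambda}( I')$.

  If $F$ is a point, then the other two quotients are each concentrated in one degree as well.
  In this case $m_{\lambda}( I') = 0$ for all $\lambda$, and $\nu( Z) = 0$ by Lemma \ref{lemma:Pi}.ii.

  It remains to treat the case $F \cong \PP^1$. By \eqref{eq:fiber}, the eigenvalues of $U$ on $\frakp$, and on its dual $A/\frakk$, are
  \begin{equation*}
    \lambda_{\pm} = t_0 \pm 2 \sqrt{\eta}.
  \end{equation*}
  The filtration \eqref{eq:filtration}, together with Lemma \ref{lemma:splitting}.ii and Lemma \ref{lemma:Pi}.ii, shows that no other eigenvalue is essential.
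  We will see that both $\lambda_+$ and $\lambda_-$ are essential.

  Choose $\omega \in \rmH^{1, 1}( Z)$ with $\omega \cdot f = 1$. Then \eqref{eq:fiber} shows
  \begin{equation*}
    A/\frakk = K[\omega]/(\omega^2 - \eta) \cong K \times K.
  \end{equation*}
  The eigenvectors of $U$ are $\sqrt{\eta} \pm \omega$. In this basis, both diagonal entries of $\mu$ are $-3/2$.
  Hence $m_{\lambda_{\pm}}( A/\frakk) = 1$ by Lemma \ref{lemma:splitting}.i. Now consider the natural surjections
  \begin{equation*}
    \rmH^{2, 0}( Z) \otimes A/\frakk \longrightarrow M'/\frakk M' \qquad\text{and}\qquad \Sigma \otimes A/\frakk \longrightarrow I'/\frakk I'.
  \end{equation*}
  Each source lies in two degrees, which $\omega \star$ exchanges bijectively. Each kernel is a graded submodule, and vanishes in the lower of the two degrees.
  So both maps are isomorphisms.

  The first isomorphism gives $m_{\lambda_{\pm}}( M) \geq h^{2, 0}( Z) > 0$.
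  The second shows that $I'_{\lambda_{\pm}}$ needs $\dim \Sigma \geq 2$ generators.
  Using Lemma \ref{lemma:Pi}.i, we conclude $\nu( Z) = 2$.
\end{proof}

\section{Rational curves on $S$} \label{sec:curves}

We return to the sixfold $S$ of Section \ref{sec:moduli}. Let $j: D \hookrightarrow S$ be the inclusion.
For $a \in \rmH^k( D)$, let $j_* a \in \rmH^{k+2}( S)$ be dual to $a \cap [D]$. Since $a$ extends to a neighborhood of the Cartier divisor $D$, we have
\begin{equation} \label{eq:self}
  (j_* a)|_D = - h a.
\end{equation}
We identify $\rmH^*( \Kum)$ with the even cohomology of $J$, and pull its classes back to $D$. Put
\begin{equation*}
  V := \rmH^{2, 0}( J) \qquad\text{and}\qquad B( \sigma, \sigma') := \int_J \sigma \bar{\sigma}' \Theta \quad\text{for } \sigma, \sigma' \in V.
\end{equation*}
Then $\dim V = 3$, and $B$ is a definite hermitian form. We also put
\begin{equation*}
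  W := \C[x, y]/(x^2, y^2).
\end{equation*}
For $g, g' \in W$, let $\{g, g'\}$ denote the coefficient of $xy$ in $g g'$.

The integrals below are integrals of $\sigma \bar{\sigma}'$ over two-dimensional algebraic cycle classes on spaces that are proper over $\Kum$.
Such an integral depends only on the direct image of the cycle class in $\Kum$.
Removing $64$ points does not affect the Chow group of two-dimensional cycles, so we may compute this direct image over $\Kum^{\circ}$.
By \eqref{eq:c1V}, the direct images of $h_{\pm}$ and $h_{\pm}^2$ along $P_{\pm} \to J^{\circ}$ are $1$ and $-2 \Theta$, respectively.
\begin{lemma} \label{lemma:classical}
  The formula $\sigma \otimes g \mapsto g( \Theta, \Theta') \cup j_* \sigma$ defines an isomorphism
  \begin{equation*}
    V \otimes W \cong \rmH^{[2]}( S).
  \end{equation*}
  For real $g, g' \in W$, we have $(\sigma \otimes g, \overline{\sigma' \otimes g'}) = - B( \sigma, \sigma') \{g, g'\}$.
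\end{lemma}
\begin{proof}
  Put $L := uv$. According to \cite{Ki, KL}, the Hodge-Deligne polynomial of the stable locus $S \setminus D$ is
  \begin{multline*}
    \frac{(1 - uL)^3 (1 - vL)^3 - L^4 (1-u)^3 (1-v)^3}{(1-L)(1-L^2)}\\
      - \frac{1}{2} \Big( \frac{(1-u)^3 (1-v)^3}{1-L} + \frac{(1+u)^3 (1+v)^3}{1+L} \Big).
  \end{multline*}
  Its terms of the form $u^2 L^p$ add up to $-3 u^2 (1 + L)$.
  By Lemma \ref{lemma:S}, the corresponding terms for $D$ add up to $3 u^2 (1 + L)(1 + L + L^2)$.
  The sum is $3 u^2 L (1 + L)^2$. Hence $\rmH^{[2]}( S)$ consists of $\rmH^{3, 1}$, $\rmH^{4, 2}$ and $\rmH^{5, 3}$, of dimensions $3$, $6$ and $3$.

  Let $g$ be a quadratic form in $\Theta$ and $\Theta'$. Using \eqref{eq:self}, we get
  \begin{equation*}
    \int_S g \cdot j_* \sigma \cdot j_* \bar{\sigma}' = - \int_D \sigma \bar{\sigma}' h g.
  \end{equation*}
  The direct images of $h$, $h^2$ and $h^3$ along $P_+ \times_{J^{\circ}} P_- \to J^{\circ}$ are $0$, $2$ and $-12 \Theta$.
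  Since $\Theta'|_D = 3 \Theta + h$, those of $h \Theta^2$, $h \Theta \Theta'$ and $h \Theta'^2$ are $0$, $2 \Theta$ and $0$.
  We have to divide by the degree of the double cover of $D$.
  So the integral is $0$, $-B( \sigma, \sigma')$ and $0$ for $g = \Theta^2$, $\Theta \Theta'$ and $\Theta'^2$, respectively.

  It follows that $j_*: V \to \rmH^{3, 1}( S)$ is injective, and hence bijective.
  By Poincar\'{e} duality, $\Theta^2$ and $\Theta'^2$ then annihilate $\rmH^{3, 1}( S)$. So our map is well-defined, and the pairing is as stated.
  This pairing on $V \otimes W$ is nondegenerate, so the map is injective. Both sides have dimension $12$.
\end{proof}

A curve class $d$ on $S$ is determined by its bidegree $(a, b) := (\Theta \cdot d, \Theta' \cdot d)$, and $c_1( S) \cdot d = a + b$.
We define an endomorphism $\Phi_{a, b}$ of $\rmH^{[2]}( S)$ by
\begin{equation*}
  (\Phi_{a, b}( \alpha), \beta) = \langle \alpha, \beta \rangle_{0, 2, d} \qquad\text{for all } \beta \in \rmH^{[-2]}( S).
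\end{equation*}
It lowers the degree in $x$ and $y$ by $a + b - 1$.
\begin{lemma} \label{lemma:lines}
  The endomorphism $\Phi_{0, 1}$ is the tensor product of $\id_V$ with the map
  \begin{equation*}
    1 \mapsto -2, \qquad x \mapsto -2x, \qquad y \mapsto -2y + 4x, \qquad xy \mapsto -2xy.
  \end{equation*}
\end{lemma}
\begin{proof}
  Curves of bidegree $(0, 1)$ lie in the fibers of $D \to \Kum$. Over $\Kum^{\circ}$, they are the lines in the quadrics $\PP^1 \times \PP^1$.
  Their normal bundle in $S$ is $\calO^{\oplus 4} \oplus \calO( -1)$, so they are unobstructed.
  As the involution in Lemma \ref{lemma:S}.ii exchanges the two rulings, their moduli space is $P_+$, with universal curve
  \begin{equation*}
    \pr: P_+ \times_{J^{\circ}} P_- \longrightarrow P_+.
  \end{equation*}
  Let $g$ and $g'$ be monomials in $\Theta$ and $\Theta'$ whose degrees add up to two. Using \eqref{eq:self}, we see that
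  $\langle g \cdot j_* \sigma, g' \cdot j_* \bar{\sigma}' \rangle_{0, 2, (0, 1)}$ is the integral of $\sigma \bar{\sigma}'$ over the direct image in $J$ of
  \begin{equation*}
    \pr_*( h g) \cdot \pr_*( h g').
  \end{equation*}
  We have $\pr_*( h) = 1$ and $\pr_*( h^2) = 2 h_+ - 2 \Theta$, so $\pr_*( h \Theta') = 2 h_+ + \Theta$.
  The direct images of this class and of its square in $J^{\circ}$ are $2$ and $-4 \Theta$. For
  \begin{equation*}
    (g, g') = (1, \Theta \Theta'), \quad (\Theta, \Theta'), \quad (\Theta, \Theta), \quad (\Theta', \Theta'),
  \end{equation*}
  the invariant is therefore $B( \sigma, \sigma')$ times $2$, $2$, $0$ and $-4$, respectively.
  Comparing this with the pairing in Lemma \ref{lemma:classical} proves the claim.
\end{proof}

All Gromov-Witten invariants of $S$ vanish unless $a, b \geq 0$.
This follows from Lemma \ref{lemma:duality} if $C$ is not hyperelliptic, and then from Lemma \ref{lemma:S}.iv and deformation invariance in general. We write
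\begin{equation*}
  Q^d e^{\tau \cdot d} = s^a q^b,
\end{equation*}
and let $t$ denote the collection of all $t_i$ with $\deg( \phi_i) \neq 2$.
Since $s$ and $q$ have degree one, the structure constants of $\star$ lie in $\C[s, q][\![t]\!]$. For the rest of this section, we put $t = 0$.
\begin{proposition} \label{prop:small}
  At $t = 0$, the operator $T := \Theta \star + 2s$ on $\rmH^{[2]}( S)$ is the tensor product of $\id_V$ with the map
  \begin{align*}
    1 & \mapsto x, & x & \mapsto 4sy + 4s^2 + 8sq,\\
    y & \mapsto xy + 8sq, & xy & \mapsto 8sqx + (4s^2 + 8sq) y + 16 sq^2 + 32 s^2 q.
  \end{align*}
  The operator $T' := \Theta' \star + 2q$ is obtained by exchanging $x$ with $y$, and $s$ with $q$.
\end{proposition}
\begin{proof}
  These formulas involve only the classes $\Theta$ and $\Theta'$, Gromov-Witten invariants, and the subspace $\rmH^{3, 1}( S)$, which varies continuously in families.
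  By Lemma \ref{lemma:S}.iv, we may thus assume that $C$ is not hyperelliptic.

  The divisor axiom states
  \begin{equation*}
    \Theta \star = \Theta \cup + \sum a s^a q^b \Phi_{a, b} \qquad\text{and}\qquad \Theta' \star = \Theta' \cup + \sum b s^a q^b \Phi_{a, b}.
  \end{equation*}
  In particular, we have
  \begin{equation} \label{eq:potential}
    q \partial_q T = s \partial_s T'.
  \end{equation}
  Due to Lemma \ref{lemma:duality}, we obtain $\Phi_{1, 0}$ from Lemma \ref{lemma:lines} by exchanging $x$ and $y$.
  Suppressing the factor in $V$ from the notation, we get
  \begin{align*}
    T( 1) & = x, & T( x) & = 4sy + \alpha, & T( y) & = xy + \beta,\\
    T'( 1) & = y, & T'( y) & = 4qx + \alpha', & T'( x) & = xy + \beta'.
  \end{align*}
  Here $\alpha, \beta, \alpha', \beta'$ are quadratic forms in $s$ and $q$ with coefficients in $\End( V)$.
  The first two are divisible by $s$, and the last two by $q$.

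  We apply the relation $T T' = T' T$ to $1$, $x$ and $y$. This gives $\beta = \beta'$ and
  \begin{align*}
    T( xy) & = (16 sq - \beta) x + \alpha y + 4s \alpha',\\
    T'( xy) & = (16 sq - \beta) y + \alpha' x + 4q \alpha.
  \end{align*}
  In particular, $\beta = c s q$ for some $c \in \End( V)$. Applying \eqref{eq:potential} to $x$ and $y$, we find
  \begin{equation*}
    \alpha = e s^2 + c s q \qquad\text{and}\qquad \alpha' = e' q^2 + c s q
  \end{equation*}
  with $e, e' \in \End( V)$. Finally, we apply \eqref{eq:potential} to $xy$. The coefficient of $x$ gives $16 - c = c$. The constant term gives
  \begin{equation*}
    2 e' s q^2 + c s^2 q = 2 e s^2 q + c s q^2.
  \end{equation*}
  Hence $c = 8$ and $e = e' = 4$, as required.
\end{proof}

Put $k_0 := \R( s, \sqrt{sq})$ and $k := k_0 \otimes_{\R} \C$. Let $W_0 \subseteq W \otimes k$ be spanned by
\begin{equation*}
  w_1 := y - x + 2(s - q) \qquad\text{and}\qquad w_2 := xy - 2qx - 2sy - 4sq.
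\end{equation*}
The operator $\mu$ acts on $1, x, y, xy$ with eigenvalues $-1, 0, 0, 1$. Thus we have
\begin{equation} \label{eq:gram}
  \{w_2, w_2\} = 0, \quad \{w_1, w_2\} = 4(s-q), \quad \{\mu w_2, w_1\} = - \{\mu w_1, w_2\} = 2(s-q).
\end{equation}
Regarding $\Theta \star$ and $\Theta' \star$ as operators on $W \otimes k$, Proposition \ref{prop:small} yields
\begin{equation} \label{eq:W0}
  \begin{aligned}
    \Theta \star w_1 & = -4s w_1 + w_2, & \qquad \Theta \star w_2 & = -4s w_2,\\
    \Theta' \star w_1 & = -4q w_1 - w_2, & \Theta' \star w_2 & = -4q w_2.
  \end{aligned}
\end{equation}
\begin{corollary} \label{cor:eigenvalues}
  At $t = 0$, the operator $U$ acts on $\rmH^{[2]}( S) \otimes k$ through the factor $W$. Its eigenspaces form an orthogonal decomposition
  \begin{equation*}
    W \otimes k = W_0 \oplus W_+ \oplus W_-
  \end{equation*}
  defined over $k_0$. Their dimensions are $2$, $1$ and $1$, and the eigenvalues are $-4(s+q)$, $8 \sqrt{sq}$ and $-8 \sqrt{sq}$.
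\end{corollary}
\begin{proof}
  We have $U = \Theta \star + \Theta' \star$, and this is $-4(s+q)$ on $W_0$ by \eqref{eq:W0}.
  The element $1$ generates $W \otimes k$ under the two operators, and their difference sends it to $\pm w_1$. So they agree modulo $W_0$.
  Modulo $W_0$, we moreover have
  \begin{equation*}
    T^2( 1) = T( x) \equiv 4s T( 1) - 4s^2 + 16sq.
  \end{equation*}
  Since $1$ and $x$ form a basis of the quotient, $\Theta \star = T - 2s$ has the two eigenvalues $\pm 4 \sqrt{sq}$ on it.
  The eigenspaces of $U$ are orthogonal because $U$ is self-adjoint.
\end{proof}
\begin{lemma} \label{lemma:ten}
  At $t = 0$, the operators $\gamma \star$ with $\gamma \in \rmH^{[0]}( S)$ span a subspace of dimension at least $10$ in $\End_k( V \otimes W_0)$.
\end{lemma}
\begin{proof}
  These operators commute with $U$, so they preserve $V \otimes W_0$.
  Since $1, x, w_1, w_2$ is a basis of $W[s, q]$ over $\C[s, q]$, their matrices on $V \otimes W_0$ have entries in $\C[s, q]$.
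  It is therefore enough to prove the bound after putting $s = 0$.

  Then only curves in the fibers of $D \to \Kum$ contribute. On their moduli spaces, the maps $\pi \circ \ev_i$ to $\Kum$ agree for all marked points.
  Using \eqref{eq:self}, this shows
  \begin{equation*}
    (j_* \kappa \star j_* a, j_* b) = (D \star j_*( \kappa a), j_* b)
  \end{equation*}
  for all $\kappa \in \rmH^{1, 1}( J)$ and $a, b \in \rmH^*( D)$.
  By the hard Lefschetz theorem, there is a unique $\rho_{\kappa} \in \End( V)$ with $\kappa \sigma = \Theta \rho_{\kappa}( \sigma)$ for all $\sigma \in V$.
  The classes $j_* b$ span a space containing $\rmH^{[-2]}( S)$. So we conclude
  \begin{equation*}
    j_* \kappa \star (\sigma \otimes g) = D \star \big( \rho_{\kappa}( \sigma) \otimes x g \big)
  \end{equation*}
  for all $g \in W$. At $s = 0$, we have $x w_1 = w_2$ and $x w_2 = 0$. Moreover, $D = 3 \Theta - \Theta'$ acts on $w_2$ as $4q$ by \eqref{eq:W0}. Hence
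  \begin{equation*}
    j_* \kappa \star (\sigma \otimes w_1) = 4q \, \rho_{\kappa}( \sigma) \otimes w_2 \qquad\text{and}\qquad j_* \kappa \star (\sigma \otimes w_2) = 0.
  \end{equation*}
  The map $\kappa \mapsto \rho_{\kappa}$ is injective, because the products $\sigma \bar{\sigma}'$ span $\rmH^{2, 2}( J)$.
  Thus we have nine linearly independent operators of this nilpotent shape. The identity is a tenth one.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

In view of Theorem \ref{thm:parity}, it suffices to prove the following.
\begin{proposition} \label{prop:nuS}
  We have $\nu( S) = 1$.
\end{proposition}
We have to pass from $t = 0$ to general $t$, where eigenvalues could split further.
This will be controlled by a theorem of Schur \cite{Sch}, in the form given by Jacobson \cite{Ja}.
For a six-dimensional vector space $N$ over an algebraically closed field $K$ of characteristic zero, it says the following.
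Every commutative subalgebra of $\End( N)$ has dimension at most $10$, and those of dimension $10$ are exactly the algebras
\begin{equation} \label{eq:schur}
  K \cdot \id \oplus \Hom( N/N', N')
\end{equation}
with $N' \subseteq N$ of dimension three.

Put $R := k[\![t]\!]$, and let $K$ be an algebraic closure of its field of fractions. We can compute $\nu( S)$ over $K$.
The derivations $\partial_{\gamma}$ act on $R$ as the linear combinations of $s \partial_s$, $q \partial_q$ and the $\partial/\partial t_i$.
Their ring of constants is $\C$. By Hensel's lemma, the decomposition in Corollary \ref{cor:eigenvalues} lifts to a decomposition
\begin{equation*}
  \rmH^{[2]}( S) \otimes R = N_0 \oplus N_+ \oplus N_-
\end{equation*}
into free modules of ranks $6$, $3$ and $3$. All operators $\gamma \star$ preserve it, and no two summands have an eigenvalue of $U$ in common.
\begin{lemma} \label{lemma:Npm}
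  No eigenvalue of $U$ on $N_+$ or $N_-$ is essential.
\end{lemma}
\begin{proof}
  Modulo $t$, the module $N_{\pm}$ is $V \otimes W_{\pm}$.
  By Lemma \ref{lemma:classical} and Corollary \ref{cor:eigenvalues}, the hermitian form on this space is $B$ times a nonzero element of $k_0$.
  It is anisotropic, since $B$ is definite and $k_0$ is formally real.
  Looking at terms of lowest order in $t$, we see that the hermitian form on $N_{\pm}$ is anisotropic as well.

  Hence Lemma \ref{lemma:reduced} shows $\fraka_{\lambda} = K$ for each eigenvalue $\lambda$ on $N_{\pm}$. This algebra is Gorenstein.
\end{proof}
\begin{lemma} \label{lemma:N0}
  The operator $U$ has only one eigenvalue $\lambda$ on $N_0$, and $\fraka_{\lambda}$ has the form \eqref{eq:schur}. In particular, $\fraka_{\lambda}$ is not Gorenstein.
\end{lemma}
\begin{proof}
  The image of $A$ in $\End( N_0 \otimes K)$ is a commutative subalgebra. Its dimension is at least $10$ by Lemma \ref{lemma:ten} and semicontinuity.
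  So it has the form \eqref{eq:schur}. This algebra is local, and its socle has dimension nine.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nuS}]
  Let $\lambda = \tr( U|_{N_0})/6 \in R$ be the eigenvalue in Lemma \ref{lemma:N0}. It remains to show $m_{\lambda}( M) > 0$.

  Using Lemma \ref{lemma:local}.i, we write $U = \lambda + n$ and $\gamma \star = \partial_{\gamma} \lambda + n_{\gamma}$ on $N_0$, with $n$ and $n_{\gamma}$ nilpotent.
  We have $n_{\Theta}^2 = 0$ by Lemma \ref{lemma:N0}. Modulo $t$, the image of $n_{\Theta}$ is $V \otimes w_2$ by \eqref{eq:W0}.
  Hence the image $N'$ of $n_{\Theta}$ is a direct summand of rank three in $N_0$, and $n_{\Theta}$ induces an isomorphism
  \begin{equation} \label{eq:identify}
    N_0/N' \cong N'.
  \end{equation}
  By Lemma \ref{lemma:N0}, the maps $n$ and $n_{\gamma}$ lie in $\Hom( N_0/N', N')$, and the $n_{\gamma}$ span this space over $K$.
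  We choose a basis of $N_0$ that contains a basis of $N'$.

  Now apply Lemma \ref{lemma:splitting}.i over $R$. It makes $N_0(\!(z)\!)$ a direct summand of the quantum connection. On this summand, the operators
  \begin{align*}
    \nabla' := \nabla + \lambda/z & = z \partial_z - z^{-1} n + \mu_0 + O( z),\\
    \nabla'_{\gamma} := \nabla_{\gamma} - \partial_{\gamma} \lambda/z & = \partial_{\gamma} + z^{-1} n_{\gamma} + \Gamma_{\gamma} + O( z)
  \end{align*}
  still commute. Here $\mu_0$ is the diagonal block of $\mu$, and $\Gamma_{\gamma} \in \End( N_0)$. The coefficients of $z^{-1}$ in their commutators are
  \begin{align*}
    \partial_{\gamma} n_{\delta} - \partial_{\delta} n_{\gamma} + [\Gamma_{\gamma}, n_{\delta}] - [\Gamma_{\delta}, n_{\gamma}] & = 0,\\
    - \partial_{\gamma} n + n_{\gamma} + [n_{\gamma}, \mu_0] - [\Gamma_{\gamma}, n] & = 0.
  \end{align*}
  For $g \in \End( N_0)$, let $g^{\flat}: N' \to N_0/N'$ be the induced map. Composing both equations with the projection onto $N_0/N'$, we obtain
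  \begin{equation} \label{eq:flat}
    \Gamma_{\gamma}^{\flat} n_{\delta} = \Gamma_{\delta}^{\flat} n_{\gamma} \qquad\text{and}\qquad \mu_0^{\flat} n_{\gamma} + \Gamma_{\gamma}^{\flat} n = 0.
  \end{equation}
  Via \eqref{eq:identify}, these are equations between $3 \times 3$ matrices, and $n_{\Theta}$ is the identity matrix.
  The first equation gives $\Gamma_{\gamma}^{\flat} = \Gamma_{\Theta}^{\flat} n_{\gamma}$, and then $\Gamma_{\Theta}^{\flat} [n_{\gamma}, n_{\delta}] = 0$.
  These commutators span all traceless matrices over $K$. Hence $\Gamma_{\Theta}^{\flat} = 0$, and therefore $\Gamma_{\gamma}^{\flat} = 0$ for all $\gamma$.
  The second equation in \eqref{eq:flat} now gives $\mu_0^{\flat} = 0$.

  Thus $\mu_0$ and all $\Gamma_{\gamma}$ preserve $N'$. It follows that $\nabla'$ and all $\nabla'_{\gamma}$ preserve the lattice
  \begin{equation*}
    \calL := N_0[\![z]\!] + z^{-1} N'[\![z]\!].
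  \end{equation*}
  So $\nabla'$ is regular singular, and its exponents are the eigenvalues of its residue on the free $R$-module $\calL/z \calL$.
  This residue commutes with the connection induced by the $\nabla'_{\gamma}$.
  Hence its characteristic polynomial has coefficients in $\C$, and we may compute it at $t = 0$.

  At $t = 0$, we have $n = 0$ by Corollary \ref{cor:eigenvalues}.
  The residue is then block triangular, with diagonal blocks $\mu_0$ on $N_0/N'$ and $\mu_0 - 1$ on $N'$.
  Moreover, $\mu_0$ is $\mu$ followed by the orthogonal projection onto $V \otimes W_0$.
  By \eqref{eq:gram}, it acts as $1/2$ on $N' = V \otimes w_2$, and as $-1/2$ on $N_0/N'$.

  So all six exponents are $-1/2$, and $m_{\lambda}( M) = 6$. Hence $\lambda$ is essential, and it is the only essential eigenvalue by Lemma \ref{lemma:Npm}.
\end{proof}
\begin{remark}
  In genus three, the semiorthogonal decomposition in \cite{ST} contains the derived category of $\mathrm{Sym}^2 C$.
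  We expect the summands $N_+$ and $N_-$ to correspond to two copies of this surface.
  The summand $N_0$ has the same algebra and the same exponents as the Jacobian $J$ in Example \ref{ex:nu}.
  It arises from the lines in $D$, and it appears only once because the monodromy over $\Kum^{\circ}$ exchanges the two rulings.
  This interpretation is not used in the proofs.
\end{remark}

\end{document}
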